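\documentclass{amsart}
\usepackage{amssymb}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Hm}{\mathcal H}
\newcommand{\e}{\varepsilon}

\title[The relaxed liquid crystal energy]{Partial regularity of minimizers of the relaxed energy for the Oseen-Frank model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{49N60, 58E20, 76A15}
\keywords{Liquid crystals, relaxed energy, partial regularity, defect measure}

\begin{document}

\begin{abstract}
We prove that, for arbitrary positive Frank constants, every minimizer of the relaxed Oseen-Frank energy is smooth up to the boundary outside a compact rectifiable set of finite length. This follows from a theorem on minimizing sequences in homotopy classes, valid for all strongly elliptic quadratic energies, all closed targets and all dimensions $n\ge 3$. The weak limit of such a sequence is smooth outside a compact $(n-2)$-rectifiable set of finite measure, and the defect measure is absolutely continuous with respect to the Hausdorff measure on this set. No monotonicity formula is used.
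\end{abstract}

\maketitle

\section{Introduction}

In a nematic liquid crystal, the mean direction of the molecules is described by a unit vector field $u$ on a domain $\Omega\subset\R^3$. Equilibria are the critical points of the energy $E(u;\Omega)=\int_\Omega W\,dx$ with the Oseen-Frank density
\begin{equation}\label{OF}
W=k_1(\operatorname{div}u)^2+k_2(u\cdot\operatorname{curl}u)^2
+k_3|u\times\operatorname{curl}u|^2
+k_4[\operatorname{tr}(\nabla u)^2-(\operatorname{div}u)^2],
\end{equation}
where $k_1,k_2,k_3>0$. Hardt, Kinderlehrer and Lin \cite{HKL1}, \cite{HKL2} showed that the singular set of a minimizer in $H^1(\Omega;S^2)$ has dimension below one. Dai, Fu, Wang and Wang \cite{DFWW} recently proved that it stays away from the boundary.

Minimizing among smooth maps is a different problem. Already for the Dirichlet integral, Hardt and Lin \cite{HL} found boundary data $g$ for which the infimum over smooth maps exceeds the minimum in $H^1$. One is thus led to the relaxed energy
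\begin{equation}\label{relaxed}
F(u)=\inf\Big\{\liminf_{j\to\infty}E(u_j;\Omega):\
u_j\in C^\infty(\overline\Omega;S^2),\ u_j|_{\partial\Omega}=g,\
u_j\rightharpoonup u\text{ in }H^1\Big\}.
\end{equation}
For the Dirichlet integral, Bethuel, Brezis and Coron \cite{BBC} expressed $F$ through the length of a minimal connection of the singularities of $u$. In that case Giaquinta, Modica and Sou\v cek \cite{GMS1} proved that minimizers are smooth outside a closed set of dimension at most one. They went on to study the relaxed energy for the density \eqref{OF} in \cite{GMS2}, and Hong \cite{Ho} obtained partial regularity for minimizers of a modified relaxed energy. To our knowledge, partial regularity for the minimizers of $F$ itself has remained open when the constants are unequal. Our first result settles this question.

\begin{thmA}
Let $\Omega\subset\R^3$ be a bounded smooth domain, and let $k_1,k_2,k_3>0$ and $k_4\in\R$. Suppose that $g:\partial\Omega\to S^2$ has a smooth extension $\overline\Omega\to S^2$. Then every minimizer $u$ of $F$ is a weak solution of the Oseen-Frank equilibrium system. Moreover, there is a compact, countably $1$-rectifiable set $\Sigma\subset\overline\Omega$ with $\Hm^1(\Sigma)<\infty$ such that $u\in C^\infty(\overline\Omega\setminus\Sigma;S^2)$.
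\end{thmA}

The argument is not tied to dimension three or to the sphere. Let $\Omega\subset\R^n$, $n\ge3$, be a bounded smooth domain, let $N\subset\R^m$ be a closed smooth submanifold, and let $g:\partial\Omega\to N$ be smooth. We consider $E(u;\Omega)=\int_\Omega W(x,u,\nabla u)\,dx$ with
\begin{equation}\label{W}
W(x,y,p)=A(x,y)(p,p)+b(x,y)\cdot p+c(x,y).
\end{equation}
The coefficients are smooth on $\overline\Omega\times\R^m$, the form $A$ is symmetric, and for some $\lambda>0$
\begin{equation}\label{ell}
A(x,y)(p,p)\ge\lambda|p|^2\qquad\text{for all }x\in\overline\Omega,\ y\in N,\ p\in\R^{m\times n}.
\end{equation}
This class includes the cholesteric energy and prescribed external fields. Let $P(y)$ be the orthogonal projection onto $T_yN$. A map $u\in H^1(\Omega;N)$ is a weak solution if
\begin{equation}\label{EL}
\int_\Omega W_p(x,u,\nabla u)\cdot\nabla(P(u)\varphi)+W_y(x,u,\nabla u)\cdot P(u)\varphi\,dx=0
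\end{equation}
for all $\varphi\in C_0^\infty(\Omega;\R^m)$.

Let $\mathcal C$ be a nonempty union of homotopy classes, relative to $\partial\Omega$, of Lipschitz maps $\overline\Omega\to N$ with boundary value $g$. Let $u_j\in\mathcal C$ satisfy $E(u_j;\Omega)\to\inf_{\mathcal C}E$. After passing to a subsequence, $u_j\rightharpoonup u$ in $H^1$ and, as measures on $\overline\Omega$,
\begin{equation}\label{mu}
\mu_j:=(1+|\nabla u_j|^2)\,dx\rightharpoonup\mu=(1+|\nabla u|^2)\,dx+\nu .
\end{equation}
The defect measure $\nu$ is the weak limit of $|\nabla(u_j-u)|^2dx$.

\begin{thmB}
In this situation there is a compact set $\Sigma\subset\overline\Omega$ with $\Hm^{n-2}(\Sigma)<\infty$ such that:
\begin{enumerate}
\item[(i)] $u\in C^\infty(\overline\Omega\setminus\Sigma;N)$, and $u$ is a weak solution in all of $\Omega$;
\item[(ii)] $\Sigma$ is countably $(n-2)$-rectifiable;
\item[(iii)] $\nu=\Theta\,\Hm^{n-2}|_\Sigma$, where $c_0\le\Theta<\infty$ almost everywhere and $c_0>0$ depends only on $\Omega$, $N$, $W$ and $g$.
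\end{enumerate}
\end{thmB}

For the $p$-energy, minimizing sequences of continuous maps and their defect measures were analyzed by Lin \cite{Li}, and Theorem B extends his result for $p=2$. The proofs in \cite{GMS1} and \cite{Li} use the monotonicity formula, which is not available for \eqref{OF} or \eqref{W}. We do not decide here whether $u$ can be singular on a subset of $\Sigma$ of positive $\Hm^{n-2}$-measure.

We work directly with the maps $u_j$, so no representation formula for $F$ is needed. The main point is that every competitor must be continuous and must lie in the right homotopy class. The interpolation lemmas of Schoen and Uhlenbeck \cite{SU} and of Luckhaus \cite{Lu} create singularities. We show that these can be avoided when the energy on a $2$-skeleton is small, by combining an obstruction argument with the shrinking construction of White \cite{Wh}. The resulting inequality allows a blow-up argument as in \cite{HKL1}, applied to the whole measure $\mu$. For (ii) and (iii) we choose a $2$-skeleton which misses a given part of $\Sigma$. This use of null projections goes back to Almgren's work on elliptic parametric problems \cite{Al}.

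Section 2 contains the comparison maps. Interior regularity is proved in Section 3, and the defect measure is studied in Section 4. In Section 5 we treat the boundary and finish the proofs of both theorems.

\section{Comparison maps in a homotopy class}

Constants $C$ depend only on $\Omega$, $N$, $W$ and $g$. We write $\Pi$ for the nearest point projection onto $N$ and $\nabla_T$ for the gradient along a cell. By \eqref{W} and \eqref{ell},
\begin{equation}\label{growth}
\tfrac\lambda2|p|^2-C\le W(x,y,p)\le C(1+|p|^2)\qquad\text{for }y\in N.
\end{equation}
A \emph{complex of size $h$} is a finite $n$-dimensional cell complex whose cells are boxes with all edges of length between $h$ and $2h$. The cells are glued along whole faces, and each meets at most $C(n)$ others.

\begin{lemma}\label{shrink}
Let $\mathcal K$ be a complex of size $h$, and let $\mathcal X$ be a subcomplex of dimension at most $n-1$ which contains the $2$-skeleton. For every Lipschitz map $U:\mathcal K\to N$ and every $\eta>0$ there is a Lipschitz map $V$, homotopic to $U$ relative to $\mathcal X$, such that
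\[
\int_{\mathcal K}|\nabla V|^2\le
C\sum_{\sigma\in\mathcal X,\ \dim\sigma\ge2}h^{n-\dim\sigma}\int_\sigma|\nabla_TU|^2+\eta .
\]
\end{lemma}

\begin{proof}
We modify $U$ successively for $k=3,\dots,n$. Identify each $k$-cell $\tau\notin\mathcal X$ with $[-1,1]^k$, and put $S(z)=z/\max(|z|_\infty,s)$ on it, where $0<s<1$. Let $S$ be the identity on $\mathcal X$ and on the $(k-1)$-skeleton. Extend $S$ to the remaining cells by coning from their centers. Then $S$ is Lipschitz and maps every cell into itself, so it is homotopic to the identity relative to $\mathcal X$. Since $k\ge3$,
\[
\int_\tau|\nabla_T(U\circ S)|^2\le Ch\int_{\partial\tau}|\nabla_TU|^2+s^{k-2}\int_\tau|\nabla_TU|^2 .
\]
Replace $U$ by $U\circ S$. The last term can be made as small as we wish, and later steps do not change the map on the $k$-skeleton. Summing over the cells and iterating in $k$ gives the claim.
\end{proof}

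\begin{lemma}\label{small}
A Lipschitz map $S^2\to N$ with sufficiently small Dirichlet integral is homotopic to a constant.
\end{lemma}

\begin{proof}
Average the map over geodesic discs of radius $t\in(0,\pi]$. By the Poincar\'e inequality, all these averages are close to $N$. Composing them with $\Pi$ gives a homotopy from the map to a constant.
\end{proof}

From now on $\delta=1/l$ with an integer $l\ge2$, and $h=\delta r$ with $0<r\le\operatorname{diam}\Omega$.

\begin{lemma}\label{extension}
There is $\e_1>0$ with the following property. Let $Q\subset\overline\Omega$ be a box with edges between $r$ and $6r$, subdivided into a complex of size $h$, and let $K^k$ be the $k$-skeleton of $\partial Q$. Let $y\in N$, and let $w,f:Q\to N$ be Lipschitz maps with $|f-y|\le\e_1$ and
\begin{equation}\label{H}
\int_{K^2}|\nabla_Tw|^2+h\int_{K^1}|\nabla_Tw|^2+h^{-1}\int_{K^1}|w-y|^2\le\e_1^2 .
\end{equation}
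Then there is a Lipschitz map $v:Q\to N$, homotopic to $w$ relative to $\partial Q$, with
\[
E(v;Q)\le E(f;Q)+C\delta\int_Q(1+|\nabla f|^2)\,dx+C\,I(Q),
\]
where
\[
I(Q)=\sum_{k=1}^{n-1}h^{n-k}\int_{K^k}\big(|\nabla_Tw|^2+|\nabla_Tf|^2\big)+h^{n-3}\int_{K^1}|w-f|^2 .
\]
\end{lemma}

\begin{proof}
Put
\[
\mathcal K=\partial Q\times[0,h],\qquad
\mathcal X=(\partial Q\times\{0,h\})\cup(K^1\times[0,h]).
\]
The subcomplex $\mathcal X$ contains the $2$-skeleton of $\mathcal K$. By \eqref{H} and the Sobolev inequality on each edge, $|w-y|\le C\e_1$ on $K^1$. We may therefore define $U:\mathcal X\to N$ by $U(x,0)=w(x)$, $U(x,h)=f(x)$ and
\[
U(x,t)=\Pi\big((1-t/h)w(x)+(t/h)f(x)\big)\qquad\text{for }x\in K^1 .
\]

We claim that $U$ extends continuously to $\mathcal K$. This property depends only on the homotopy class of $U$. Deforming $f$ through $\Pi((1-s)f+sy)$, we may thus assume for the claim that $f\equiv y$. Collapse $\partial Q\times\{h\}$ to a point, and denote the cone over a set $K\subset\partial Q$ by $\mathsf CK$. Then $U$ is defined on $Y=\partial Q\cup\mathsf CK^1$, and we must extend it to $\mathsf C\partial Q$. By the homotopy extension property, it suffices to show that $U|_Y$ is homotopic to a constant.

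For each $2$-cell $\sigma$ of $\partial Q$, the Dirichlet integral of $U$ over $\partial(\sigma\times[0,h])$ is at most $C\e_1^2$. By Lemma \ref{small}, $U$ extends over $\sigma\times[0,h]$. Hence $U$ extends to $\partial Q\cup\mathsf CK^2$. Since $n\ge3$, the complex $K^2$ is simply connected, so the pair $(\mathsf CK^2,K^2)$ is $2$-connected. The two-dimensional complex $\mathsf CK^1$ can therefore be deformed into $K^2$ inside $\mathsf CK^2$, keeping $K^1$ fixed. It follows that $U|_Y$ is homotopic to $w\circ\pi$ for some map $\pi:Y\to\partial Q$. But $w|_{\partial Q}$ is homotopic to a constant, because it extends over $Q$. This proves the claim.

Return to the given $f$. Let $q$ be the center of $Q$, and put $Q'=q+(1-\delta)(Q-q)$. The map
\[
(x,t)\mapsto q+(1-\delta t/h)(x-q)
\]
identifies $\mathcal K$ with the closure of $Q\setminus Q'$, with bi-Lipschitz constant $C(n)$. Define $v$ to be the extended map $U$ on this shell, and
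\[
v(x)=f\big(q+(x-q)/(1-\delta)\big)\qquad\text{on }Q'.
\]

Next we correct the homotopy class. Take a small ball $D$ inside an $n$-cell of the shell. The restriction of $v$ to $Q\setminus D$ is a homotopy from $w|_{\partial Q}$ to $v|_{\partial D}$. Redefine $v$ in $D$ by running this homotopy backwards and filling the center with a copy of $w$. Then $v$ is homotopic to $w$ relative to $\partial Q$. By uniform approximation we make $v$ Lipschitz without changing it on $\mathcal X\cup Q'$.

Now apply Lemma \ref{shrink} on the shell. For each edge $\gamma$ of $\partial Q$,
\[
\int_{\gamma\times[0,h]}|\nabla_TU|^2\le
Ch\int_\gamma\big(|\nabla_Tw|^2+|\nabla_Tf|^2\big)+Ch^{-1}\int_\gamma|w-f|^2 .
\]
So the new map satisfies $E(v;Q\setminus Q')\le C\,I(Q)+C\delta|Q|$. Finally, a change of variables gives
$E(v;Q')\le E(f;Q)+C\delta\int_Q(1+|\nabla f|^2)\,dx$.
\end{proof}

\section{Interior regularity under a small energy condition}

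Let $u_j$, $u$, $\mu$ and $\nu$ be as in \eqref{mu}. We may assume that $u_j\to u$ almost everywhere. Put $\eta_j=E(u_j;\Omega)-\inf_{\mathcal C}E$, so that $\eta_j\to0$. If a Lipschitz map $v$ on a box $Q$ is homotopic to $u_j$ relative to $\partial Q$, then
\begin{equation}\label{min}
E(u_j;Q)\le E(v;Q)+\eta_j .
\end{equation}

Set $\kappa=4\sqrt n$. Given a ball $B_{\kappa r}\subset\Omega$, take its center as the origin and let $T=[-3r,3r]^n\subset B_{\kappa r}$. For $a\in[0,h]^n$, let $S_a^k$ be the $k$-skeleton of the cubical grid with vertices $a+h\Z^n$. By Fubini's theorem, for every Borel function $\psi\ge0$,
\begin{equation}\label{fubini}
h^{-n}\int_{[0,h]^n}\Big(h^{n-k}\int_{S_a^k\cap T}\psi\,d\Hm^k\Big)da=\binom nk\int_T\psi\,dx .
\end{equation}
The $l$ cubes
\begin{equation}\label{cubes}
a+[-ih,ih]^n,\qquad l<i\le2l,
\end{equation}
contain $B_r$, lie in $T$, and have disjoint boundaries.

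\begin{lemma}\label{compare}
For every $\delta$ there is $\e(\delta)>0$ with the following property. Let $B=B_{\kappa r}\subset\Omega$ and $y\in N$ satisfy
\[
r^{2-n}\mu(B)+r^{-n}\int_B|u-y|^2dx\le\e(\delta),
\]
and let $f:B\to N$ be Lipschitz with $|f-y|\le\e_1$. Then there is a cube $Q$ with $B_r\subset Q\subset B$ such that
\begin{equation}\label{comp}
\begin{split}
E(u;Q)+\lambda\nu(B_r)\le{}&E(f;Q)+C\delta\Big(\mu(B)+\int_B|\nabla f|^2dx\Big)\\
&+\frac{C}{\delta r^2}\int_B|u-f|^2dx .
\end{split}
\end{equation}
The constant $C$ does not depend on $\delta$.
\end{lemma}

\begin{proof}
By \eqref{fubini} and Chebyshev's inequality, for each $j$ there is a shift $a$ such that
\[
h^{n-k}\int_{S_a^k\cap T}\psi\,d\Hm^k\le C\int_T\psi\,dx,\qquad 1\le k\le n-1,
\]
for each of the functions $\psi=|\nabla u_j|^2$, $|\nabla f|^2$, $|u_j-f|^2$ and $|u_j-y|^2$. Note that $\limsup_j\mu_j(T)\le\mu(B)$. For large $j$, the left side of \eqref{H} with $w=u_j$ is therefore at most $C\delta^{-n}\e(\delta)$ on every cube \eqref{cubes}. We choose $\e(\delta)$ so that this is at most $\e_1^2$.

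The boundaries of these cubes are disjoint, so one of them, say $Q_j$, satisfies
\[
I(Q_j)\le C\delta\Big(\mu_j(T)+\int_T|\nabla f|^2dx+h^{-2}\int_T|u_j-f|^2dx\Big).
\]
Along a subsequence, $Q_j$ converges to a cube $Q$. By Lemma \ref{extension} and \eqref{min}, $\limsup_jE(u_j;Q_j)$ is bounded by the right side of \eqref{comp}.

On the other hand, \eqref{ell} gives
\[
W(x,u_j,\nabla u_j)\ge W(x,u_j,\nabla u)+W_p(x,u_j,\nabla u)\cdot\nabla(u_j-u)+\lambda|\nabla(u_j-u)|^2 .
\]
Integrate over $Q_j$. The first term on the right converges to $E(u;Q)$. The second tends to zero, since $1_{Q_j}W_p(x,u_j,\nabla u)$ converges strongly in $L^2$. The lower limit of the third is at least $\lambda\nu(B_r)$.
\end{proof}

Write
\[
M(x,r)=r^{2-n}\mu(B_r(x)),\qquad \Phi(x,r)=M(x,r)+r .
\]
Let $u_B$ be the mean of $u$ over $B=B_{\kappa r}(x)$, and let $y\in N$ be a point nearest to it. Then $|u-y|\le2|u-u_B|$. Apply Lemma \ref{compare} with $f\equiv y$, and use \eqref{growth} and the Poincar\'e inequality. We obtain $\e'(\delta)>0$ such that $M(x,\kappa r)\le\e'(\delta)$ implies
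\begin{equation}\label{cacc}
M(x,r)\le C_1\delta M(x,\kappa r)+\frac{C_1}{\delta r^n}\int_B|u-u_B|^2dx+C_1r^2 .
\end{equation}

\begin{lemma}\label{variation}
For every $\varphi\in C_0^\infty(\Omega;\R^m)$, the left side of \eqref{EL} evaluated at $u_j$ tends to zero. Consequently,
\begin{equation}\label{almostEL}
\Big|\int_\Omega A(x,u)(\nabla u,P(u)\nabla\varphi)\,dx\Big|\le C\int_\Omega|\varphi|\,d\mu+C\int_\Omega|\nabla\varphi|\,dx .
\end{equation}
\end{lemma}

\begin{proof}
For $|t|\le t_0(\varphi)$ the maps $\Pi(u_j+t\varphi)$ belong to $\mathcal C$. Their energies $e_j(t)$ satisfy $e_j(t)\ge e_j(0)-\eta_j$, and $e_j''$ is bounded independently of $j$. Hence $e_j'(0)\to0$, which is the first assertion. The integrand of $e_j'(0)$ differs from $2A(x,u_j)(\nabla u_j,P(u_j)\nabla\varphi)$ by at most $C|\varphi|(1+|\nabla u_j|^2)+C|\nabla\varphi|$. Letting $j\to\infty$ gives \eqref{almostEL}.
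\end{proof}

\begin{lemma}\label{decay}
There are $\e_0>0$ and $\theta\in(0,1)$ such that, if $B_r(x)\subset\Omega$ and $\Phi(x,r)\le\e_0$, then $\Phi(x,\theta r)\le\frac12\Phi(x,r)$.
\end{lemma}

\begin{proof}
Fix $\delta$ with $C_1\delta\le\kappa^{-3}$. Consider any balls $B_{r_k}(x_k)\subset\Omega$ with $\Phi_k:=\Phi(x_k,r_k)\to0$, and put
\[
v_k(z)=\Phi_k^{-1/2}\big(u(x_k+r_kz)-u_{B_{r_k}(x_k)}\big),\qquad z\in B_1 .
\]
Then $\int_{B_1}|\nabla v_k|^2\le1$. Along a subsequence, $x_k\to x_*$, the maps $u(x_k+r_k\,\cdot)$ converge in $L^2$ to a point $y\in N$, and $v_k\to v$ weakly in $H^1$ and strongly in $L^2$. Since $P(u)\nabla u=\nabla u$ and $v$ has mean zero, $v$ takes values in $T_yN$.

Use \eqref{almostEL} with $\varphi(x)=\psi((x-x_k)/r_k)$ and divide by $r_k^{n-2}\Phi_k^{1/2}$. As $r_k\le\Phi_k$, the right side becomes $O(\Phi_k^{1/2})$. Thus
\[
\int_{B_1}A(x_*,y)(\nabla v,\nabla\psi)\,dz=0\qquad\text{for all }\psi\in C_0^\infty(B_1;T_yN).
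\]
This is a strongly elliptic system with constant coefficients, so
\begin{equation}\label{linear}
\rho^{-n}\int_{B_\rho}|v-v_{B_\rho}|^2dz\le C\rho^2\qquad\text{for }0<\rho\le1 .
\end{equation}

Let $m_i=\limsup_kM(x_k,\kappa^{-i}r_k)/\Phi_k$. For each fixed $i$, inequality \eqref{cacc} applies at the radius $\kappa^{-i-1}r_k$ when $k$ is large. Together with \eqref{linear} and $r_k^2/\Phi_k\to0$, it gives
\[
m_0\le1,\qquad m_{i+1}\le\kappa^{-3}m_i+C\kappa^{-2i}.
\]
Hence $m_i\le C_2\kappa^{-2i}$, with $C_2$ independent of the sequence of balls. Choose $\theta=\kappa^{-i}$ with $C_2\theta^2+\theta<\frac12$. Then every such sequence has a subsequence along which $\Phi(x_k,\theta r_k)<\frac12\Phi_k$. The existence of $\e_0$ follows by contradiction.
\end{proof}

We will use the following classical fact (see \cite{Gi}, \cite{Mo}). A H\"older continuous weak solution of a strongly elliptic quasilinear system with smooth coefficients and quadratic growth in the gradient is smooth. The same holds up to a smooth part of the boundary carrying smooth Dirichlet data.

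\begin{proposition}\label{regular}
Let $x\in\Omega$ and $\liminf_{r\to0}M(x,r)<2^{2-n}\e_0$. Then $x$ has a neighborhood $G$ in which $u$ is a smooth solution of \eqref{EL} and $\nu(G)=0$. Moreover, $M(z,\rho)\to0$ as $\rho\to0$ for all $z\in G$.
\end{proposition}

\begin{proof}
Choose $R$ with $B_R(x)\subset\Omega$ and $\Phi(x,R)<2^{2-n}\e_0$. Then $\Phi(z,R/2)\le\e_0$ for all $z\in B_{R/2}(x)$. Iterating Lemma \ref{decay}, we find $\alpha>0$ with
\begin{equation}\label{morrey}
\Phi(z,\rho)\le C(\rho/R)^{2\alpha}\Phi(x,R)\qquad\text{for }z\in B_{R/2}(x),\ \rho\le R/2 .
\end{equation}
By Morrey's lemma, $u$ is H\"older continuous in $B_{R/2}(x)$.

Let $G=B_{R/4}(x)$ and fix any $\delta$. If $r$ is small, then for every $z\in G$ the hypothesis of Lemma \ref{compare} holds on $B_{\kappa r}(z)$ with $y=u(z)$, and $|u-y|\le\e_1/2$ there. Let $f$ be the projection onto $N$ of a mollification of $u$, and let $f\to u$ uniformly and in $H^1$. Then $W(x,f,\nabla f)\to W(x,u,\nabla u)$ in $L^1$, and \eqref{comp} gives
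\[
\nu(B_r(z))\le C\delta\mu(B_{\kappa r}(z)).
\]
Cover $G$ by such balls, chosen so that the enlarged balls have bounded overlap. We get $\nu(G)\le C\delta\mu(\overline\Omega)$ for every $\delta$, so $\nu(G)=0$.

Thus $u_j\to u$ strongly in $H^1_{loc}(G)$, and $u$ solves \eqref{EL} in $G$ by Lemma \ref{variation}. In local coordinates on $N$, the classical fact above shows that $u$ is smooth.
\end{proof}

\section{The defect measure on sets with null projections}

Call a compact set $K\subset\R^n$ \emph{thin} if, in some orthonormal coordinates, its projections onto all coordinate $(n-2)$-planes have measure zero. A thin set has zero Lebesgue measure. The next lemma needs no smallness assumption.

\begin{lemma}\label{thin}
If $K\subset\Omega$ is thin, then $\mu(K)=0$.
\end{lemma}

\begin{proof}
Use the coordinates in the definition. We first show that, for every ball $B_{\kappa r}\subset\Omega$,
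\begin{equation}\label{offK}
\mu(B_r)\le C\mu(B_{\kappa r}\setminus K).
\end{equation}

Fix $\delta$, and let $O$ be an open neighborhood of $K$. The skeleton $S_a^2$ meets $O$ only if $\pi(a)\in\pi(O)+h\Z^{n-2}$ for one of the coordinate projections $\pi:\R^n\to\R^{n-2}$. For a given $\pi$, the set of such $a\in[0,h]^n$ has measure at most $h^2|\pi(O)|$. Since $K$ is compact and thin, we can choose $O$ so that $S_a^2\cap O=\emptyset$ for at least half of the shifts.

By \eqref{fubini} and Chebyshev's inequality, for each $j$ one of these shifts satisfies
\[
h^{n-2}\int_{S_a^2\cap T}|\nabla u_j|^2\le C\mu_j(T\setminus O),\qquad
\sum_{k=2}^{n-1}h^{n-k}\int_{S_a^k\cap T}|\nabla u_j|^2\le C\mu_j(T).
\]
For one of the cubes \eqref{cubes}, say $Q$, the second sum restricted to $\partial Q$ is at most $C\delta\mu_j(T)$. Apply Lemma \ref{shrink} to $u_j$ with $\mathcal K=Q$ and $\mathcal X=\partial Q\cup(S_a^2\cap Q)$. By \eqref{min} and \eqref{growth},
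\[
\mu_j(B_r)\le C\mu_j(T\setminus O)+C\delta\mu_j(T)+Cr^n+C\eta_j .
\]
The sets $T$ and $T\setminus O$ are compact. Letting $j\to\infty$, we obtain
\[
\mu(B_r)\le C\mu(B_{\kappa r}\setminus K)+C\delta\mu(B_{\kappa r})+Cr^n .
\]
Here $r^n\le C\mu(B_{\kappa r}\setminus K)$, because $\mu\ge dx$ and $|K|=0$. Now $\delta\to0$ gives \eqref{offK}.

Cover $K$ by balls of a small radius $r$ centered on $K$, such that the enlarged balls have bounded overlap. By \eqref{offK},
\[
\mu(K)\le C\mu\big(\{x:0<\operatorname{dist}(x,K)<\kappa r\}\big),
\]
and the right side tends to zero with $r$.
\end{proof}

\section{Boundary regularity and proofs of Theorems A and B}

Near a point of $\partial\Omega$ we flatten the boundary, so that $\overline\Omega$ becomes $\{x_n\ge0\}$. The new density again satisfies \eqref{W} and \eqref{ell}. Along a subsequence, the new measures $\mu$ and $\nu$ exist and are comparable with the old ones. Extend $g$ to be independent of $x_n$. In the next proof, all balls are intersected with $\{x_n\ge0\}$.

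\begin{proposition}\label{boundary}
\textup{(a)} There is $\e_2>0$ such that the conclusions of Proposition \ref{regular} hold in a neighborhood of $x$ in $\overline\Omega$ whenever $x\in\partial\Omega$ and $\liminf_{r\to0}M(x,r)<\e_2$.

\textup{(b)} In a boundary chart, let $K\subset\{x_n=0\}$ be thin with respect to coordinates whose last axis is the $x_n$-axis. Then $\mu(K)=0$.
\end{proposition}

\begin{proof}
Consider balls centered on $\{x_n=0\}$. In the shifted grid, replace the hyperplane $\{x_n=a_n\}$ by $\{x_n=0\}$. In place of \eqref{cubes}, use the boxes
\[
\big(a'+[-ih,ih]^{n-1}\big)\times[0,a_n+ih],\qquad l<i\le2l,
\]
where $a=(a',a_n)$. These boxes are complexes of size $h$, and their boundaries are disjoint outside $\{x_n=0\}$. The cells not contained in $\{x_n=0\}$ lie in the corresponding $S_a^k$, so \eqref{fubini} controls them. On the remaining cells $u_j=g$. If also $f=g$ on $\{x_n=0\}$, these cells contribute at most $C\delta r^n\le C\delta\mu(B)$ to $I(Q)$. If $y$ is the value of $g$ at the center, they contribute at most $C\delta^{-n}r^2$ to \eqref{H}, and $r^2\le Cr^{2-n}\mu(B)$.

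Our competitors agree with $u_j$ on all of $\partial Q$, so they keep the boundary value $g$. Hence Lemma \ref{compare} holds for such $f$ and $y$, with a box in place of the cube. Take $f=g$ and use the Poincar\'e inequality for $u-g$, which vanishes on $\{x_n=0\}$. This gives \eqref{cacc} with $u_B$ replaced by $g$.

In the proof of Lemma \ref{decay} we now set $v_k(z)=\Phi_k^{-1/2}(u-g)(x_k+r_kz)$. The contribution of $\nabla g$ to $\nabla v_k$ is $O(r_k\Phi_k^{-1/2})$, which tends to zero. The limit $v$ solves the same linear system in the half ball and vanishes on its flat part. Therefore $\rho^{-n}\int_{B_\rho}|v|^2\le C\rho^2$, which replaces \eqref{linear}. Thus Lemma \ref{decay} also holds for balls centered on the boundary, with possibly different constants.

Suppose that $x$ is a boundary point and $\Phi(x,R)$ is small. Iteration gives \eqref{morrey} for centers on the boundary. Let $z\in B_{R/8}(x)$ have height $d>0$ and projection $z'$ on the boundary. Then $\Phi(z,\rho)\le C\Phi(z',2\rho)$ for $d\le\rho\le R/4$. In particular $\Phi(z,d)\le\e_0$, and the interior lemma continues the decay below the radius $d$. So \eqref{morrey} holds for all centers near $x$, and $u$ is H\"older continuous up to the boundary.

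By Proposition \ref{regular}, $u$ is a solution at the interior points near $x$, and $\nu$ vanishes there. Hence $u$ is smooth up to the boundary near $x$. We may then take $f=u$ in the boundary version of Lemma \ref{compare}. The covering argument of Proposition \ref{regular} shows that $\nu$ also vanishes on the boundary near $x$. This proves (a), since finitely many charts cover $\partial\Omega$.

For (b), repeat the proof of Lemma \ref{thin} with the boxes above. Only the $2$-cells not contained in $\{x_n=0\}$ need to avoid $O$. The cells in $\{x_n=0\}$ contribute at most $C\delta r^n$.
\end{proof}

\begin{proof}[Proof of Theorem B]
Let $\e_*=\min\{2^{2-n}\e_0,\e_2\}$ and
\[
\Sigma=\Big\{x\in\overline\Omega:\ \liminf_{r\to0}r^{2-n}\mu(B_r(x))\ge\e_*\Big\}.
\]
By Propositions \ref{regular} and \ref{boundary}, the set $\Sigma$ is compact, $u$ is a smooth solution on $\overline\Omega\setminus\Sigma$, and $\nu$ is concentrated on $\Sigma$. The lower density bound and the Vitali covering lemma give $\Hm^{n-2}(S)\le C\mu(S)$ for every Borel set $S\subset\Sigma$. So $\Hm^{n-2}(\Sigma)<\infty$. In particular $|\Sigma|=0$, and therefore
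\begin{equation}\label{lower}
\nu=\mu|_\Sigma\ge c_0\,\Hm^{n-2}|_\Sigma .
\end{equation}

A compact set of finite $\Hm^{n-2}$-measure has zero $2$-capacity \cite[Section 4.7]{EG}. Hence there are smooth functions $0\le\chi_k\le1$, equal to $1$ near $\Sigma$, which tend to zero in $H^1$ and almost everywhere. Using $(1-\chi_k)\varphi$ in \eqref{EL} and letting $k\to\infty$, we see that $u$ is a weak solution in $\Omega$. This proves (i).

To prove (ii), recall the Besicovitch-Federer projection theorem \cite[Theorem 18.1]{Ma}: a purely $k$-unrectifiable Borel set of finite $\Hm^k$-measure projects to a null set on almost every $k$-plane. If $\Sigma$ were not countably $(n-2)$-rectifiable, it would contain a compact, purely $(n-2)$-unrectifiable set $K$ with $\Hm^{n-2}(K)>0$. We may assume that $K$ lies either in $\Omega$ or in the flat part of one boundary chart.

In the first case, $K$ is thin in almost every orthonormal frame. In the second case, apply the projection theorem in $\R^{n-1}=\{x_n=0\}$ to choose the first $n-1$ axes. The projections of $K$ onto the coordinate $(n-2)$-planes containing the $x_n$-axis are null as well, since they lie in $\{x_n=0\}$. In both cases $\mu(K)=0$, by Lemma \ref{thin} or Proposition \ref{boundary}(b). This contradicts \eqref{lower}.

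Finally, a compact $\Hm^{n-2}$-null set is thin in every frame. By Lemma \ref{thin}, Proposition \ref{boundary}(b) and inner regularity, $\nu$ is absolutely continuous with respect to the finite measure $\Hm^{n-2}|_\Sigma$. The Radon-Nikod\'ym theorem and \eqref{lower} give (iii).
\end{proof}

\begin{proof}[Proof of Theorem A]
The last term of \eqref{OF} is a null Lagrangian, so its integral over a Lipschitz map depends only on $g$. As in \cite{HKL1}, we may therefore replace $k_4$ by $\lambda=\min\{k_1,k_2,k_3\}$, which changes $F$ by a constant. For $|u|=1$ the density becomes
\[
\lambda|\nabla u|^2+(k_1-\lambda)(\operatorname{div}u)^2
+(k_2-\lambda)(u\cdot\operatorname{curl}u)^2+(k_3-\lambda)|u\times\operatorname{curl}u|^2 ,
\]
which satisfies \eqref{W} and \eqref{ell}.

Let $\mathcal C$ be the class of all Lipschitz extensions of $g$ with values in $S^2$. Each of them is a limit, uniformly and in $H^1$, of smooth extensions. Hence $\inf_{\mathcal C}E$ equals the infimum over smooth extensions, and by \eqref{relaxed} this number is $\min F$. If $u$ minimizes $F$, a diagonal argument gives smooth maps $u_j\in\mathcal C$ with $u_j\to u$ in $L^2$ and $E(u_j;\Omega)\to\inf_{\mathcal C}E$. They are bounded in $H^1$, so $u_j\rightharpoonup u$. Theorem B with $n=3$ and $N=S^2$ completes the proof.
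\end{proof}

\begin{thebibliography}{DFWW}

\bibitem[Al]{Al} F. J. Almgren, \emph{Existence and regularity almost everywhere of solutions to elliptic variational problems among surfaces of varying topological type and singularity structure}, Ann. of Math. \textbf{87} (1968), 321--391.

\bibitem[BBC]{BBC} F. Bethuel, H. Brezis and J.-M. Coron, \emph{Relaxed energies for harmonic maps}, in Variational Methods, Birkh\"auser, 1990, 37--52.

\bibitem[DFWW]{DFWW} Z. Dai, H. Fu, H. Wang and W. Wang, \emph{Boundary regularity for Oseen-Frank minimizers with arbitrary positive splay, twist, and bend constants}, arXiv:2608.22287.

\bibitem[EG]{EG} L. C. Evans and R. F. Gariepy, \emph{Measure Theory and Fine Properties of Functions}, CRC Press, 1992.

\bibitem[Gi]{Gi} M. Giaquinta, \emph{Multiple Integrals in the Calculus of Variations and Nonlinear Elliptic Systems}, Princeton Univ. Press, 1983.

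\bibitem[GMS1]{GMS1} M. Giaquinta, G. Modica and J. Sou\v cek, \emph{The Dirichlet energy of mappings with values into the sphere}, Manuscripta Math. \textbf{65} (1989), 489--507.

\bibitem[GMS2]{GMS2} M. Giaquinta, G. Modica and J. Sou\v cek, \emph{Liquid crystals: relaxed energies, dipoles, singular lines and singular points}, Ann. Scuola Norm. Sup. Pisa \textbf{17} (1990), 415--437.

\bibitem[HKL1]{HKL1} R. Hardt, D. Kinderlehrer and F.-H. Lin, \emph{Existence and partial regularity of static liquid crystal configurations}, Comm. Math. Phys. \textbf{105} (1986), 547--570.

\bibitem[HKL2]{HKL2} R. Hardt, D. Kinderlehrer and F.-H. Lin, \emph{Stable defects of minimizers of constrained variational principles}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{5} (1988), 297--322.

\bibitem[HL]{HL} R. Hardt and F.-H. Lin, \emph{A remark on $H^1$ mappings}, Manuscripta Math. \textbf{56} (1986), 1--10.

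\bibitem[Ho]{Ho} M.-C. Hong, \emph{Partial regularity of weak solutions of the liquid crystal equilibrium system}, Indiana Univ. Math. J. \textbf{53} (2004), 1401--1414.

\bibitem[Li]{Li} F.-H. Lin, \emph{Mapping problems, fundamental groups and defect measures}, Acta Math. Sin. (Engl. Ser.) \textbf{15} (1999), 25--52.

\bibitem[Lu]{Lu} S. Luckhaus, \emph{Partial H\"older continuity for minima of certain energies among maps into a Riemannian manifold}, Indiana Univ. Math. J. \textbf{37} (1988), 349--367.

\bibitem[Ma]{Ma} P. Mattila, \emph{Geometry of Sets and Measures in Euclidean Spaces}, Cambridge Univ. Press, 1995.

\bibitem[Mo]{Mo} C. B. Morrey, \emph{Multiple Integrals in the Calculus of Variations}, Springer, 1966.

\bibitem[SU]{SU} R. Schoen and K. Uhlenbeck, \emph{A regularity theory for harmonic maps}, J. Differential Geom. \textbf{17} (1982), 307--335.

\bibitem[Wh]{Wh} B. White, \emph{Infima of energy functionals in homotopy classes of mappings}, J. Differential Geom. \textbf{23} (1986), 127--142.

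\end{thebibliography}
\end{document}
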